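\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\def\eps{\varepsilon}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\Prob{{\mathbb P}}
\def\A{{\mathcal A}}
\def\C{{\mathcal C}}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Zero-noise limits and wild attractors]
{Zero-noise limits and stochastic stability of wild attractors for interval maps}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider small random perturbations of smooth interval maps with non-flat
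critical points and only repelling cycles. No condition is placed on the
recurrence of the critical orbits or on the growth of derivatives along them.
We prove that every zero-noise limit is a convex combination of an absolutely
continuous invariant measure and a measure in the closed convex hull of the
limit distributions of the critical orbits. It follows that the stationary
measures of a unimodal map with a wild Cantor attractor concentrate on that
attractor, and that Fibonacci maps of high critical order are stochastically
stable. So is every unimodal map in our class whose critical point is generic
for an absolutely continuous invariant measure.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Our purpose is to decide whether wild attractors of interval maps survive small
random noise. We do so by locating the zero-noise limits of a general smooth
interval map. Let $I=[0,1]$, and let $\A$ be the class of $C^1$ maps
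$f:I\to(0,1)$ such that
\begin{itemize}
\item the critical set $\Crit=\{f'=0\}$ is a finite subset of $(0,1)$, and $f$
is $C^3$ outside it;
\item near each $c\in\Crit$ we have $f(x)=f(c)\pm|h(x)|^{\ell}$, where $\ell>1$
is the \emph{order} of $c$, $h$ is a $C^3$ local diffeomorphism with $h(c)=0$,
and the sign may depend on the side of $c$;
\item all periodic orbits are hyperbolic repelling.
\end{itemize}
The requirement $f(I)\subset(0,1)$ leaves room for noise. We write $|E|$ for
Lebesgue measure, and \emph{acip} for an absolutely continuous $f$-invariant
probability measure.

Suppose that $f$ is unimodal, with $\Crit=\{c\}$. The set $\omega(c)$ is a
\emph{wild attractor} if it is a Cantor set whose basin
$\{x:\omega(x)\subset\omega(c)\}$ is meagre but has positive Lebesgue measure.
Answering a question of Milnor \cite{Mi}, Bruin, Keller, Nowicki \& van Strien
\cite{BKNS} showed that Fibonacci maps of large critical order have a wild
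attractor: a random walk on the levels around $c$ drifts towards $c$. See
\cite{Br98,DG} for further examples.

The random orbits we study are $x_{n+1}=g_n(x_n)$, where the $g_n$ are
independent with common law $\theta_\eps$.

\begin{definition}\label{def:noise}
A family $(\theta_\eps)$ of Borel probability measures on $C^1(I,I)$, indexed
by small $\eps>0$, is an \emph{admissible noise} for $f$ if
\begin{equation}\label{eq:N1}
\sup_I|g-f|\le\eps \quad\text{and}\quad \sup_I|g'-f'|\le\eps
\end{equation}
for $\theta_\eps$-a.e.\ $g$, and there is a non-decreasing function
$\rho:[0,\infty)\to[0,1]$ with $\lim_{t\to0}\rho(t)=0$ such that
\begin{equation}\label{eq:N2}
\theta_\eps\{g: g(x)\in E\}\le\rho(|E|/\eps)
\end{equation}
for all $\eps$, all $x\in I$ and all Borel sets $E$.
\end{definition}

An example is $g=f+\eps\xi$, where $\xi$ has any density on $[-1,1]$, symmetric
or not. A probability measure $\mu_\eps$ is \emph{stationary} if
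$\mu_\eps=\int g_*\mu_\eps\,d\theta_\eps(g)$. A \emph{zero-noise limit} is a
weak$^*$ limit of stationary measures $\mu_{\eps_i}$, $\eps_i\to0$, for some
admissible noise. A point $x$ is \emph{generic} for $\mu$ if
$\frac1n\sum_{j<n}\delta_{f^j(x)}\to\mu$. If Lebesgue-a.e.\ point is generic for
$\mu$, we call $\mu$ \emph{the physical measure} of $f$. We then say that $f$ is
\emph{stochastically stable} if $\mu$ is its only zero-noise limit. This notion
is central to the programme of Palis \cite{Pa}.

For maps with critical points and an acip, stochastic stability has been proved
under expansion hypotheses on the critical orbits. Katok \& Kifer \cite{KK}
treated Misiurewicz maps, and Benedicks \& Young \cite{BY} and Baladi \& Viana
\cite{BV} treated maps of Benedicks--Carleson type. Shen \cite{Sh} proved
convergence even of the densities when $f$ is Lebesgue ergodic and
$\sum_n|Df^n(f(c))|^{-1}<\infty$ for each critical point $c$. The perturbations
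in \cite{Sh} satisfy \eqref{eq:N1} and \eqref{eq:N2}. For singular physical
measures there are results at neutral fixed points \cite{AT}, and the recent
preprint \cite{Sing} proves stability for a class of unimodal maps whose
physical measure is supported on a uniformly expanding set.

A wild attractor falls outside all of these settings, since it contains the
critical point and rules out an acip. Unlike a sink or a solenoid, it has no
small trapping neighbourhoods. Indeed, for a Fibonacci map with uniform additive
noise, the support of every stationary measure contains the whole interval
between $f(c)$ and $f^2(c)$. To our knowledge, stochastic stability has not been
established for any wild attractor.

Our first theorem applies to every map in $\A$. Let $\C(f)$ be the closed convex
hull of the set of weak$^*$ accumulation points of the sequences
$$
\frac1n\sum_{j=0}^{n-1}\delta_{f^j(c)},\qquad c\in\Crit .
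$$
It is a compact convex set of invariant probability measures, all supported on
$\bigcup_c\omega(c)$.

\begin{maintheorem}\label{thm:A}
Let $f\in\A$. Every zero-noise limit $\nu$ of $f$ can be written as
$$
\nu=(1-t)\,\nu_0+t\,\nu_1,\qquad t\in[0,1],
$$
where $\nu_0$ is an acip and $\nu_1\in\C(f)$. (A term with coefficient zero is
omitted.) In particular, if $f$ has no acip then $\nu\in\C(f)$.
\end{maintheorem}

The last assertion has a deterministic precedent in the work of Hofbauer \&
Keller \cite{HK,Ke}: for an S-unimodal map without an acip, the averaged images
of Lebesgue measure accumulate only on $\C(f)$. For wild attractors,
Theorem~\ref{thm:A} gives the following.

\begin{maintheorem}\label{thm:B}
Let $f\in\A$ be unimodal with a wild attractor $\omega(c)$. Then every
zero-noise limit of $f$ is supported on $\omega(c)$. If $f|_{\omega(c)}$ is
uniquely ergodic, then its invariant measure is the physical measure of $f$, and
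$f$ is stochastically stable.
\end{maintheorem}

A multimodal version is given in Proposition~\ref{prop:attractor}.

\begin{corollary}\label{cor:fib}
There is $\ell_0$ such that every unimodal $f\in\A$ with Fibonacci combinatorics
and critical order $\ell\ge\ell_0$ is stochastically stable.
\end{corollary}

This covers the Fibonacci polynomials $x^\ell+a$ of large even degree,
restricted to an interval which is mapped into its interior. Our last theorem
replaces expansion along the critical orbits by a purely statistical hypothesis.

\begin{maintheorem}\label{thm:C}
Let $f\in\A$. Suppose that all critical points are generic for the same measure
$\mu$, and that $f$ has no acip different from $\mu$. Then $\mu$ is the only
zero-noise limit of $f$. In particular, a unimodal $f\in\A$ whose critical point
is generic for an acip is stochastically stable.
\end{maintheorem}

To prove Theorem~\ref{thm:A}, we pull back a small interval around $x_n$ along
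the random orbit until either it meets a critical point or the accumulated noise
becomes visible at its scale. In the first case the random orbit has been
following a critical orbit, as in the bound periods of Jakobson \cite{Ja} and
Benedicks \& Carleson \cite{BC}. In the second case one would like the noise to
spread out the law of $x_n$. Without summability this is not clear, because the
accumulated noise may consist of a great many negligible contributions. We deal
with this by exchanging the order of summation: we fix one perturbation and add
up its contributions to all \emph{later} times. These form an essentially
geometric sequence, whatever the critical orbits do.

The paper is organised as follows. Section~\ref{sec:dist} contains the
distortion estimates. In Section~\ref{sec:times} we divide the times along a
random orbit into free and bound ones. Free times are treated in
Section~\ref{sec:free}, and bound times in Section~\ref{sec:bound}, which ends
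with the proof of Theorem~\ref{thm:A}. The remaining results are deduced in
Section~\ref{sec:wild}.

\section{Distortion of pullbacks}\label{sec:dist}

This section gives a Koebe estimate for inverse branches of $f$, and shows that
it persists under noise which is small compared with the branch. Throughout,
$f\in\A$ is fixed, $\Lambda:=\max|f'|$, and $B(y,s):=(y-s,y+s)$.

\subsection{The unperturbed map}

We use three known facts about maps in $\A$.
\begin{itemize}
\item[(F1)] There are no wandering intervals \cite{SV}.
\item[(F2)] For each neighbourhood $V$ of $\Crit$ there are $C>0$ and
$\lambda>1$ such that $|Df^m(x)|\ge C\lambda^m$ whenever
$x,\dots,f^{m-1}(x)\notin V$ (Ma\~n\'e \cite{Ma}).
\item[(F3)] There is a neighbourhood $V_0$ of $\Crit$ such that the Schwarzian
derivative of $f^{m+1}$ at $x$ is negative whenever $f^m(x)\in V_0$ and
$Df^{m+1}(x)\ne0$ (van Strien \& Vargas \cite[Theorem C]{SV}).
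\end{itemize}
With $T$ ranging over subintervals of $I$, put
\begin{align*}
\gamma(\delta)&:=\sup\{|T| : |f^m(T)|\le2\delta\text{ for some }m\ge0\},\\
\sigma(m)&:=\sup\{|T| : f^m\text{ is monotone on }T\}.
\end{align*}
The sequence $\sigma(m)$ is non-increasing.

\begin{lemma}\label{lem:koebe}
We have $\lim_{\delta\to0}\gamma(\delta)=0$ and $\lim_{m\to\infty}\sigma(m)=0$.
Moreover, there is $\delta_0>0$ with the following property. If
$\delta\le\delta_0$ and $f^m$ maps an open interval $T$ diffeomorphically onto
$B(y,\delta)$, then the inverse $\phi:B(y,\delta)\to T$ satisfies
\begin{equation}\label{eq:koebe}
|\phi''/\phi'|\le 9/\delta\quad\text{on }B(y,\delta/2).
\end{equation}
\end{lemma}

\begin{proof}
If $\gamma(\delta)\not\to0$, then by compactness there is a non-degenerate
interval $T$ with $\inf_m|f^m(T)|=0$. By the Contraction Principle
\cite[IV.5.1]{MS}, $T$ is wandering or lies in the basin of a periodic
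attractor, and neither is possible. If $\sigma(m)\not\to0$, there is a
non-degenerate interval on which all iterates are monotone. It is not wandering,
so by \cite[Lemma II.3.1]{MS} each of its points is asymptotic to a periodic
orbit. As all cycles are hyperbolic repelling, such points are preperiodic and
form a countable set, a contradiction.

Choose $\tau>0$ such that $V_0$ contains the $2\tau$-neighbourhood of $\Crit$,
and let $V$ be the open $\tau$-neighbourhood of $\Crit$. Assume
$\gamma(\delta_0)<\tau$, so that the intervals $T_j:=f^j(T)$, $0\le j\le m$, are
shorter than $\tau$. Let $q\in\{0,\dots,m\}$ be minimal such that
$T_j\cap V=\emptyset$ for $q\le j<m$. Write $\phi=\zeta\circ\chi$, where
$\chi:B(y,\delta)\to T_q$ and $\zeta:T_q\to T$ are the inverses of $f^{m-q}$ and
$f^q$.

For $z\in B(y,\delta)$ and $p_j:=f^j(\phi(z))$, the chain rule and (F2) give
$$
\left|\frac{\chi''(z)}{\chi'(z)}\right|\le
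\sum_{j=q}^{m-1}\left|\frac{f''(p_j)}{f'(p_j)}\right|\frac1{|Df^{m-j}(p_j)|}\le K,
$$
where $K$ depends only on $f$ and $V$. Decrease $\delta_0$ so that
$2K\delta_0\le\log2$. Then $|\chi'|$ varies by a factor of at most $2$, and so
$$
\dist(\chi(z),\partial T_q)\ge\delta|\chi'(z)|/4\qquad\text{for }z\in B(y,\delta/2).
$$
If $q=0$ then $\zeta$ is the identity. If $q>0$ then $T_{q-1}$ meets $V$, so it
lies in $V_0$, and $\zeta$ has positive Schwarzian derivative by (F3). In either
case $|\zeta'|^{-1/2}$ is a positive concave function on $T_q$, which implies
$|\zeta''(p)/\zeta'(p)|\le2/\dist(p,\partial T_q)$. Hence
$|\phi''/\phi'|\le8/\delta+K\le9/\delta$ on $B(y,\delta/2)$.
\end{proof}

\subsection{Perturbed compositions}

Fix $\delta\le\delta_0$ and $\eps>0$, and put $r:=\delta/20$.

\begin{definition}
A \emph{chain centred at $y$} is a sequence of open intervals $T_k,\dots,T_n$ in
$I$ such that $T_n=B(y,\delta)$ and $f$ maps $T_j$ diffeomorphically onto
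$T_{j+1}$ for $k\le j<n$. We let $\phi_j:T_n\to T_j$ be the inverse of
$f^{n-j}$, and set
$$
a_j:=|\phi_j'(y)|,\qquad w_j:=\eps/a_j .
$$
We call $w_j$ the \emph{weight} of $T_j$.
\end{definition}

Thus $w_j$ measures the displacement at time $n$ caused by an error of size
$\eps$ at time $j$. Since $9/20<\log2$, \eqref{eq:koebe} gives
\begin{equation}\label{eq:dist}
a_j/2\le|\phi_j'|\le2a_j\quad\text{on }B(y,r).
\end{equation}
Integrating the lower bound over $B(y,r)$ we get
\begin{equation}\label{eq:a}
a_j\le|T_j|/r\le\sigma(n-j)/r\le1/r .
\end{equation}
From $f\circ\phi_j=\phi_{j+1}$ we get
\begin{equation}\label{eq:step}
w_n=\eps,\qquad w_j\le\Lambda w_{j+1}.
\end{equation}
The lower bound in \eqref{eq:dist} also shows that, for $w_j\le r/100$,
$z\in B(y,r/2)$ and $0\le t\le2$,
\begin{equation}\label{eq:move}
|x-\phi_j(z)|\le t\eps\ \Longrightarrow\
x=\phi_j(z')\text{ for some $z'$ with }|z'-z|\le2tw_j .
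\end{equation}

The next lemma is a backward version of the binding lemma in
\cite[Section~2]{Sh}. As there, a single sum controls the errors in both
position and derivative.

\begin{lemma}\label{lem:perturb}
Let $T_k,\dots,T_n$ be a chain centred at $y$ with $\sum_{j=k}^nw_j\le r/100$,
and let $g_k,\dots,g_{n-1}$ satisfy \eqref{eq:N1}. Then
$G:=g_{n-1}\circ\dots\circ g_k$ satisfies
$$
\frac1{3a_k}\le|G'|\le\frac3{a_k}\quad\text{on }\phi_k(B(y,r/4)).
$$
\end{lemma}

\begin{proof}
Let $k\le j<n$ and $z\in B(y,r/2)$. We have
$|g_j(\phi_j(z))-\phi_{j+1}(z)|\le\eps$. So by \eqref{eq:move}, the map
$\psi_j:=\phi_{j+1}^{-1}\circ g_j\circ\phi_j$ is defined on $B(y,r/2)$, and
$$
|\psi_j(z)-z|\le2w_{j+1}.
$$
Its derivative is
$$
\psi_j'(z)=\left(1+\frac{(g_j'-f')(\phi_j(z))\,\phi_j'(z)}{\phi_{j+1}'(z)}\right)
\frac{\phi_{j+1}'(z)}{\phi_{j+1}'(\psi_j(z))}.
$$
By \eqref{eq:N1}, \eqref{eq:dist} and \eqref{eq:a}, the first factor differs
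from $1$ by at most $4a_jw_{j+1}\le4w_{j+1}/r\le1/25$. By \eqref{eq:koebe}, the
logarithm of the second factor is at most $18w_{j+1}/\delta\le w_{j+1}/r$ in
absolute value. Therefore $\psi_j'>0$ and $|\log\psi_j'|\le9w_{j+1}/r$.

The displacements add up to at most $r/50$. Hence
$\Psi:=\psi_{n-1}\circ\dots\circ\psi_k$ is defined on $B(y,r/4)$, and there
$|\log\Psi'|\le9/100$. Since $G\circ\phi_k=\Psi$ and $2e^{9/100}<3$, the lemma
follows from \eqref{eq:dist}.
\end{proof}

\section{Free and bound times}\label{sec:times}

We now pull back intervals along a random orbit. Let
$d:=\dist(f(I),\partial I)>0$. From here on, $\delta\le\delta_0$ is so small
that $2\delta\le\gamma(\delta)<d/2$, and
$$
0<\eps\le\eta:=\frac{r}{100(1+\Lambda)} .
$$
An \emph{$\eps$-orbit} is a finite or infinite sequence $(x_j)$ of points within
distance $\eps$ of $f(I)$ such that $|x_{j+1}-f(x_j)|\le\eps$. Its points are at
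distance greater than $d/2$ from $\partial I$.

Given an $\eps$-orbit and a time $n$, put $T_n:=B(x_n,\delta)$. Suppose that a
chain $T_j,\dots,T_n$ centred at $x_n$ has been constructed. We then say that
\emph{$n$ sees $j$}, and proceed as follows.
\begin{enumerate}
\item If $w_j+\dots+w_n>\eta$, stop and call $n$ \emph{free}.
\item Otherwise, let $T_{j-1}$ be the component of $f^{-1}(T_j)$ containing
$x_{j-1}$. If $T_{j-1}$ contains a critical point, stop, call $n$ \emph{bound},
and put $k(n):=j-1$.
\item Otherwise, continue with the chain $T_{j-1},\dots,T_n$.
\end{enumerate}
For a finite $\eps$-orbit we also stop on reaching its first point. Define
$$
w(j,n):=\begin{cases} w_j&\text{if $n$ sees $j$},\\ 0&\text{otherwise}.\end{cases}
$$
This is a Borel function of $x_j,\dots,x_n$ alone.

\begin{lemma}\label{lem:times}
The procedure is well defined, and it has the following properties.
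\begin{itemize}
\item[(a)] If $n$ sees $j$, then $w_j+\dots+w_n\le r/100$, and $x_j=\phi_j(z_j)$
with $|z_j-x_n|\le r/50$.
\item[(b)] If $n$ sees $j$, then $n-j\le1/\eps$. In particular, every time of a
two-sided $\eps$-orbit is either free or bound.
\item[(c)] If $n$ is free, then $\sum_{j\le n}w(j,n)>\eta$.
\item[(d)] If $n$ is bound and $k=k(n)$, then there is $c\in\Crit$ such that
$|x_j-f^{j-k}(c)|\le\gamma(\delta)$ for $k\le j\le n$.
\end{itemize}
\end{lemma}

\begin{proof}
We show by downward induction that if $n$ sees $j$, then $x_j=\phi_j(z_j)$ with
$$
|z_j-x_n|\le2(w_{j+1}+\dots+w_n)\le2\eta .
$$
This is trivial for $j=n$. Suppose that it holds for $j$ and that we do not stop
in step (1). As $|f(x_{j-1})-x_j|\le\eps$, \eqref{eq:move} gives
$f(x_{j-1})=\phi_j(z_{j-1})$ with $|z_{j-1}-z_j|\le2w_j$. So
$f(x_{j-1})\in T_j$, and $T_{j-1}$ is defined. Its length is at most
$\gamma(\delta)<d/2$, so its closure misses $\partial I$. If it contains no
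critical point, it is therefore mapped diffeomorphically onto $T_j$, and
$x_{j-1}=\phi_{j-1}(z_{j-1})$. This completes the induction.

If $n$ sees $j<n$, then $w_{j+1}+\dots+w_n\le\eta$, and \eqref{eq:step} gives
$w_j+\dots+w_n\le(1+\Lambda)\eta=r/100$. For $j=n$ the sum is $\eps\le\eta$.
This proves (a). Each weight is at least $\eps r$ by \eqref{eq:a}, so (a)
implies (b). Part (c) is the stopping rule. For (d), take $c\in\Crit\cap T_k$.
Both $x_j$ and $f^{j-k}(c)$ lie in $T_j$, and $|T_j|\le\gamma(\delta)$ because
$f^{n-j}(T_j)\subset T_n$.
\end{proof}

Fix an admissible noise and a stationary measure $\mu_\eps$. By Kolmogorov's
extension theorem there is a stationary process $(x_n,g_n)_{n\in\Z}$ such that
$x_{n+1}=g_n(x_n)$, each $x_n$ has law $\mu_\eps$, each $g_n$ has law
$\theta_\eps$, and for every $n$ the variables $x_n,g_n,g_{n+1},\dots$ are
independent. We write $\Prob$ and $\E$ for its law and expectation. Almost
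surely $(x_n)$ is a two-sided $\eps$-orbit, and the constructions above commute
with shifting time.

\section{Absolute continuity at free times}\label{sec:free}

Here we prove the main estimate: the law of $x_0$, restricted to the event that
$0$ is free, is absolutely continuous uniformly in $\eps$. Using
Lemma~\ref{lem:koebe}, choose $N=N(\delta)\ge1$ such that $\sigma(N)\le r/54$.

\begin{proposition}\label{prop:free}
For every Borel set $E\subset I$,
$$
\Prob(0\text{ is free and }x_0\in E)\le R_\delta(|E|),\quad\text{where }
R_\delta(s):=\frac N\eta\sum_{i\ge0}2^{-i}\rho(6\cdot2^is).
$$
The function $R_\delta$ does not depend on $\eps$ or $\mu_\eps$, and
$R_\delta(s)\to0$ as $s\to0$.
\end{proposition}

\begin{proof}
The limit follows from dominated convergence. By Lemma~\ref{lem:times}(c) and
stationarity,
\begin{equation}\label{eq:transport}
\begin{split}
\eta\,\Prob(0\text{ is free and }x_0\in E)
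&\le\sum_{m\ge0}\E\big[w(-m,0)\,1_E(x_0)\big]\\
&=\E\Big[\sum_{m\ge0}w(0,m)\,1_E(x_m)\Big].
\end{split}
\end{equation}
We estimate the last expectation conditionally on $x_{-1}$ and $g_0,g_1,\dots$,
which we now regard as fixed. Since $g_{-1}$ is independent of these variables,
the conditional law $p$ of $x_0=g_{-1}(x_{-1})$ is supported on
$$
Y:=[f(x_{-1})-\eps,\ f(x_{-1})+\eps],
$$
and $p(F)\le\rho(|F|/\eps)$ for all Borel sets $F$.

Let $G_m:=g_{m-1}\circ\dots\circ g_0$, with $G_0$ the identity. For $y\in Y$,
let $v_m(y)$ be the value of $w(0,m)$ for the $\eps$-orbit
$y,G_1(y),\dots,G_m(y)$. The conditional expectation is
\begin{equation}\label{eq:cond}
\sum_{m\ge0}\int_Yv_m(y)\,1_E(G_m(y))\,dp(y).
\end{equation}
Put $u_m:=\sup_Yv_m$ and $S:=\{m\ge0:u_m>0\}$. By Lemma~\ref{lem:times}(a),
$u_m\le1$.

\begin{claim}\label{cl:one}
If $y\in Y$ and $v_m(y)>0$, then
$v_m(y)/3\le\eps|G_m'|\le3v_m(y)$ on all of $Y$.
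\end{claim}

\begin{proof}
Take the chain $T_0,\dots,T_m$ constructed along the orbit of $y$. It is centred
at $G_m(y)$, and $v_m(y)=w_0=\eps/a_0$. By Lemma~\ref{lem:times}(a), its weights
add up to at most $r/100$, and $y=\phi_0(z_0)$ with $|z_0-G_m(y)|\le r/50$.
Every point of $Y$ is within $2\eps$ of $y$. Since $r/50+4w_0<r/4$,
\eqref{eq:move} shows that $Y\subset\phi_0(B(G_m(y),r/4))$. Now apply
Lemma~\ref{lem:perturb}.
\end{proof}

\begin{claim}\label{cl:two}
If $m,n\in S$ and $n\ge m+N$, then $u_n\ge2u_m$.
\end{claim}

\begin{proof}
Choose $y\in Y$ with $v_n(y)>0$, and take the chain $T_0,\dots,T_n$ constructed
along its orbit. For this orbit $n$ sees $m$. So by Lemma~\ref{lem:times}(a) we
may apply Lemma~\ref{lem:perturb} to $T_m,\dots,T_n$ at the point $G_m(y)$.
Together with \eqref{eq:a}, this gives
$$
|(g_{n-1}\circ\dots\circ g_m)'(G_m(y))|\ge\frac1{3a_m}\ge\frac r{3\sigma(N)}\ge18 .
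$$
By Claim~\ref{cl:one}, $\eps|G_m'|\ge u_m/3$ on all of $Y$, and
$\eps|G_n'(y)|\le3u_n$. The chain rule now yields $3u_n\ge18\cdot u_m/3$.
\end{proof}

Let $m\in S$. On the interval $Y$ we have $\eps|G_m'|\ge u_m/3>0$, so $G_m$ is
injective there and $|Y\cap G_m^{-1}(E)|\le3\eps|E|/u_m$. Hence the $m$-th term
of \eqref{eq:cond} is at most $u_m\,\rho(3|E|/u_m)$. By Claim~\ref{cl:two}, for
each $i\ge0$ there are at most $N$ values of $m$ with
$u_m\in(2^{-i-1},2^{-i}]$. So \eqref{eq:cond} is at most
$$
N\sum_{i\ge0}2^{-i}\rho(6\cdot2^i|E|).
$$
This bound does not depend on the variables that we fixed, and the proposition
follows from \eqref{eq:transport}.
\end{proof}

\begin{remark}
If $n$ is bound, then $B(x_n,\delta)$ meets a critical orbit. So
$\mu_\eps(E)\le R_\delta(|E|)$ for every set $E$ at distance at least $\delta$
from the critical orbits. When $\rho(t)=O(t)$, as for uniform additive noise, we
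have $R_\delta(s)=O(s\log(1/s))$ as $s\to0$.
\end{remark}

\section{Bound times and zero-noise limits}\label{sec:bound}

We next show that the remaining part of $\mu_\eps$ is made up of initial pieces
of critical orbits, and then pass to the limit. Let
$$
U:=\bigcup_{n\text{ bound}}\{k(n),\dots,n\}\subset\Z,
$$
and split $\mu_\eps=\alpha_{\eps,\delta}+\beta_{\eps,\delta}$, where
$$
\alpha_{\eps,\delta}(E):=\Prob(0\notin U,\ x_0\in E),\qquad
\beta_{\eps,\delta}(E):=\Prob(0\in U,\ x_0\in E).
$$
Times outside $U$ are free, so Proposition~\ref{prop:free} gives
\begin{equation}\label{eq:alpha}
\alpha_{\eps,\delta}(E)\le R_\delta(|E|).
\end{equation}
Let $K_\delta$ be the closed $\gamma(\delta)$-neighbourhood of $\Crit$. For a
continuous function $\varphi$ on $I$, put
$$
M(\varphi):=\max_{\mu\in\C(f)}\int\varphi\,d\mu,\qquad
\osc_\varphi(s):=\sup_{|x-y|\le s}|\varphi(x)-\varphi(y)| .
$$

\begin{proposition}\label{prop:bound}
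For every continuous $\varphi$ and every $\kappa>0$ there is $C\ge0$,
independent of $\eps$, $\delta$ and $\mu_\eps$, such that
$$
\int\varphi\,d\beta_{\eps,\delta}\le
\big(M(\varphi)+\kappa+\osc_\varphi(\gamma(\delta))\big)\,\beta_{\eps,\delta}(I)
+C\mu_\eps(K_\delta).
$$
\end{proposition}

\begin{proof}
The integer intervals $[k(n),n]$, for $n$ bound, have bounded length by
Lemma~\ref{lem:times}(b). So each is contained in one which is maximal under
inclusion. Distinct maximal intervals have distinct left endpoints, and their
right endpoints come in the same order as their left endpoints. Truncate each
maximal interval just before the left endpoint of the next one, if they overlap.
The resulting \emph{blocks} partition $U$.

Let $L(s)$ be the number of elements of the block starting at $s$, with $L(s)=0$
if no block starts there. Each block is an initial segment of some $[k(n),n]$.
So if $L(0)>0$, Lemma~\ref{lem:times}(d) provides $c\in\Crit$ with
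\begin{equation}\label{eq:shadow}
|x_i-f^i(c)|\le\gamma(\delta)\qquad\text{for }0\le i<L(0).
\end{equation}
In particular $\Prob(L(0)>0)\le\mu_\eps(K_\delta)$.

The event $\{0\in U\}$ is the disjoint union of the events $\{L(-i)>i\}$,
$i\ge0$. By stationarity,
\begin{equation}\label{eq:blocks}
\int\varphi\,d\beta_{\eps,\delta}
=\sum_{i\ge0}\E\big[\varphi(x_0)1_{\{L(-i)>i\}}\big]
=\E\Big[\sum_{0\le i<L(0)}\varphi(x_i)\Big].
\end{equation}
The same identity for the constant function $1$ reads
$\beta_{\eps,\delta}(I)=\E[L(0)]$.

By the definition of $\C(f)$, each of the finitely many critical points
satisfies $\limsup_{L\to\infty}\frac1L\sum_{i<L}\varphi(f^i(c))\le M(\varphi)$.
Hence there is $C=C(f,\varphi,\kappa)\ge0$ such that
$$
\sum_{i=0}^{L-1}\varphi(f^i(c))\le(M(\varphi)+\kappa)L+C
\qquad\text{for all }L\ge1\text{ and }c\in\Crit .
$$
With \eqref{eq:shadow}, this bounds the sum on the right of \eqref{eq:blocks} by
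$$
\big(M(\varphi)+\kappa+\osc_\varphi(\gamma(\delta))\big)L(0)+C\,1_{\{L(0)>0\}}.
$$
Taking expectations finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $\nu=\lim_i\mu_{\eps_i}$. Stationarity and \eqref{eq:N1} give
$$
\Big|\int\varphi\circ f\,d\mu_\eps-\int\varphi\,d\mu_\eps\Big|\le\osc_\varphi(\eps)
$$
for continuous $\varphi$, so $\nu$ is $f$-invariant. Atoms of an invariant
probability measure are periodic, and no critical point is periodic. Thus
$\nu(\Crit)=0$.

First fix a small $\delta$. Along a subsequence of $(\eps_i)$, the measures
$\alpha_{\eps_i,\delta}$ and $\beta_{\eps_i,\delta}$ converge to measures
$\alpha_\delta$ and $\beta_\delta$ with sum $\nu$. For open sets $O$,
\eqref{eq:alpha} gives $\alpha_\delta(O)\le R_\delta(|O|)$, so $\alpha_\delta$
is absolutely continuous. As $\alpha_\delta\le\nu$, it follows that
\begin{equation}\label{eq:dom}
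\alpha_\delta\le\nu_{ac},
\end{equation}
where $\nu_{ac}$ is the absolutely continuous part in the Lebesgue decomposition
of $\nu$. Since $K_\delta$ is closed, Proposition~\ref{prop:bound} gives
\begin{equation}\label{eq:beta}
\int\varphi\,d\beta_\delta\le
\big(M(\varphi)+\kappa+\osc_\varphi(\gamma(\delta))\big)\beta_\delta(I)+C\nu(K_\delta).
\end{equation}

Now let $\delta\to0$ along a sequence for which $\alpha_\delta\to\alpha$ and
$\beta_\delta\to\beta$. Then $\nu=\alpha+\beta$. The bound \eqref{eq:dom} passes
to the limit, so $\alpha$ is absolutely continuous. By Lemma~\ref{lem:koebe},
$\gamma(\delta)\to0$, and hence $\nu(K_\delta)\to\nu(\Crit)=0$. Taking the limit
in \eqref{eq:beta}, and afterwards letting $\kappa\to0$, we obtain
$$
\int\varphi\,d\beta\le M(\varphi)\,\beta(I)\qquad\text{for all continuous }\varphi .
$$
Put $t:=\beta(I)$. If $t>0$, then no continuous function separates $\beta/t$
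from the compact convex set $\C(f)$, so $\nu_1:=\beta/t\in\C(f)$ by the
Hahn--Banach Theorem. In all cases $\beta$ is invariant, and therefore so is
$\alpha=\nu-\beta$. If $t<1$, then $\nu_0:=\alpha/(1-t)$ is an acip.
\end{proof}

\section{Wild attractors and generic critical points}\label{sec:wild}

It remains to apply Theorem~\ref{thm:A}. We begin with a statement which allows
several critical points.

\begin{proposition}\label{prop:attractor}
Let $f\in\A$, and let $X$ be a compact forward invariant set with $|X|=0$.
Suppose that $\omega(x)\subset X$ for Lebesgue-a.e.\ $x$ and for every
$x\in\Crit$. Then every zero-noise limit is supported on $X$. If $f|_X$ is
uniquely ergodic, then its invariant measure is the physical measure of $f$, and
$f$ is stochastically stable.
\end{proposition}

\begin{proof}
By Poincar\'e recurrence, $x\in\omega(x)$ almost everywhere for any invariant
probability measure. An acip would therefore give full mass to $X$, which is
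impossible because $|X|=0$. So by Theorem~\ref{thm:A}, every zero-noise limit
lies in $\C(f)$, and is an invariant measure supported on
$\bigcup_c\omega(c)\subset X$.

Suppose that $f|_X$ has a single invariant probability measure $\mu$. Then $\mu$
is the only zero-noise limit. If $\omega(x)\subset X$, then every accumulation
point of $\frac1n\sum_{j<n}\delta_{f^j(x)}$ is an invariant measure on $X$, so
$x$ is generic for $\mu$. Hence $\mu$ is the physical measure.
\end{proof}

We need two facts about unimodal maps in $\A$, for which see
\cite[Theorem E]{SV}, and \cite{BL} for earlier work in the case of negative
Schwarzian derivative. Such a map is Lebesgue ergodic: a Borel set $E$ with
$f^{-1}(E)=E$ has zero or full measure. If it has a wild attractor, then that
attractor has zero Lebesgue measure.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The basin of $\omega(c)$ equals its own preimage and has positive measure, so it
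has full measure. Apply Proposition~\ref{prop:attractor} with $X=\omega(c)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fib}]
By the Main Theorem of \cite{BKNS}, there is $\ell_0>2$ such that every $C^2$
unimodal map with Fibonacci combinatorics and critical order at least $\ell_0$
has $\omega(c)$ as a wild attractor. For a Fibonacci map, $f|_{\omega(c)}$ is
semi-conjugate to the golden mean rotation by a map which is one-to-one outside
a countable set, and it is uniquely ergodic, see \cite{LM,Br03}. So
Theorem~\ref{thm:B} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The first hypothesis says that $\C(f)=\{\mu\}$. So each of the measures $\nu_0$
and $\nu_1$ in Theorem~\ref{thm:A}, when present, equals $\mu$.

Now let $f$ be unimodal. As $f$ is Lebesgue ergodic, any acip is ergodic. Its
set of generic points then has positive Lebesgue measure, and hence full
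Lebesgue measure. So $f$ has at most one acip, and if there is one, it is the
physical measure. This gives the last assertion.
\end{proof}

\begin{remark}
These results also describe individual random orbits. By Breiman's law of large
numbers for Feller chains \cite{Bre}, for every starting point, almost surely
all accumulation points of $\frac1n\sum_{j<n}\delta_{x_j}$ are stationary. So in
the setting of Theorem~\ref{thm:B}, given an admissible noise, an open set
$V\supset\omega(c)$ and $\kappa>0$, we have for all sufficiently small $\eps$
and every $x_0\in I$
$$
\limsup_{n\to\infty}\frac1n\#\{0\le j<n: x_j\notin V\}\le\kappa
\qquad\text{almost surely.}
$$
\end{remark}

\end{document}
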